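\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Sharp Stability of the CKN-Inequality beyond the FS-Curve]{Sharp Stability of the Caffarelli--Kohn--Nirenberg Inequality beyond the Felli--Schneider Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stability of the Caffarelli--Kohn--Nirenberg (CKN) inequality in every dimension $d\ge2$ and in the whole subcritical range, including the region where symmetry is broken and the optimizers are not known explicitly. The optimal power of the distance to the optimizers is always an even integer, and on every line $b-a=\mathrm{const}$ it equals two with at most finitely many exceptions. We also extend the quartic inequality of Frank and Peteranderl on the Felli--Schneider (FS) curve to a sharp inequality that holds uniformly on both sides of the curve. The key step is to show that a non-trivial zero mode at a non-radial optimizer is never $L^2$-orthogonal to the optimizer. This follows from two positivity arguments on the product of two cylinders.
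\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The CKN-inequality}
Throughout this paper, functions are real-valued and
\begin{equation}\label{range}
d\geq2,\qquad a<\frac{d-2}{2},\qquad 0<b-a<1 .
\end{equation}
It is convenient to replace $(a,b)$ by
\[
q:=\frac{2d}{d-2+2(b-a)},\qquad \Lambda:=\Big(\frac{d-2-2a}{2}\Big)^2 .
\]
Then \eqref{range} corresponds bijectively to $2<q<2^*$ and $\Lambda>0$, where $2^*=2d/(d-2)$ for $d\geq3$ and $2^*=\infty$ for $d=2$. Fixing $q$ means fixing $b-a$. The inequality of Caffarelli, Kohn, and Nirenberg \cite{CKN} reads
\begin{equation}\label{CKN}
\|v\|_a^2:=\int_{\R^d}\frac{|\nabla v|^2}{|x|^{2a}}\,dx\ \geq\ C_{a,b}\,\big\||x|^{-b}v\big\|_{L^q(\R^d)}^2 .
\end{equation}
It holds on the completion $\mathcal D^1_a(\R^d)$ of $C_c^\infty(\R^d)$ in the norm $\|\cdot\|_a$. The optimal constant $C_{a,b}$ is attained \cite{CW}, and we write $\mathcal Z$ for the set of functions with equality in \eqref{CKN}.

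The shape of the optimizers changes at the FS-curve
\[
\Lambda=\Lambda_{FS}:=\frac{4(d-1)}{q^2-4}.
\]
For $\Lambda\leq\Lambda_{FS}$ they are radial and explicit, by a theorem of Dolbeault, Esteban, and Loss \cite{DEL}. For $\Lambda>\Lambda_{FS}$ no non-zero optimizer is radial, as shown by Felli and Schneider \cite{FS}; see \cite{DET} for $d=2$. In this second region no formula is known for the optimizers or for $C_{a,b}$.

\subsection{Stability for the CKN-inequality -- the main results}
For $v\neq0$ we define the relative deficit and the relative distance to the optimizers by
\[
\delta(v):=1-C_{a,b}\frac{\||x|^{-b}v\|_{L^q(\R^d)}^2}{\|v\|_a^2},
\qquad
\rho(v):=\inf_{v_*\in\mathcal Z}\frac{\|v-v_*\|_a}{\|v\|_a}.
\]
Both lie in $[0,1]$. Bianchi and Egnell \cite{BE} proved $\delta\geq c\rho^2$ for the Sobolev inequality, and Wei and Wu \cite{WW1,WW2} proved the same bound for \eqref{CKN} when $\Lambda<\Lambda_{FS}$. Frank and Peteranderl \cite[Theorem 1]{FP} showed that
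\begin{equation}\label{FP}
\delta(v)\geq c(q,d)\,\rho(v)^4\qquad\text{if }\Lambda=\Lambda_{FS},
\end{equation}
with $c(q,d)>0$, and that the power four is optimal. Since then, Li and Wei \cite{LW} have found how the constants in these bounds depend on the dimension, and analogues of \eqref{FP} for critical points were obtained in \cite{WW3,ZZ}.

These works treat $\Lambda\leq\Lambda_{FS}$, where the Hessian at an optimizer can be diagonalized explicitly. Our first result removes this restriction.

\begin{theorem}[Stability in the whole range]\label{thm1}
Assume \eqref{range}.
\begin{enumerate}
\item[(i)] Up to scalar multiples, dilations, and orthogonal transformations, there are only finitely many optimizers of \eqref{CKN}.
\item[(ii)] There are an even integer $\gamma=\gamma(q,d,\Lambda)\geq2$ and a constant $c=c(q,d,\Lambda)>0$ such that
\[
\delta(v)\geq c\,\rho(v)^\gamma\qquad\text{for all }v\in\mathcal D^1_a(\R^d)\setminus\{0\},
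\]
and no such inequality holds with a smaller power.
\item[(iii)] For every $q$ and $d$, one has $\gamma(q,d,\Lambda)=2$ for all but finitely many $\Lambda\in(0,\infty)$.
\end{enumerate}
\end{theorem}

By \cite{FP}, the value $\Lambda_{FS}$ is one of the exceptions in (iii). Our second result describes the transition at this value from both sides.

\begin{theorem}[Uniform stability across the FS-curve]\label{thm2}
Let $d\geq2$ and $2<q<2^*$. There are $\eta,c>0$, depending only on $q$ and $d$, such that the following holds whenever $|\Lambda-\Lambda_{FS}|\leq\eta$. The optimizer of \eqref{CKN} is unique up to the symmetries in Theorem \ref{thm1}(i), and
\begin{equation}\label{uniform}
\delta(v)\geq c\,\big(|\Lambda-\Lambda_{FS}|\,\rho(v)^2+\rho(v)^4\big)\qquad\text{for all }v\in\mathcal D^1_a(\R^d)\setminus\{0\}.
\end{equation}
Conversely, for every $t\in(0,\eta]$ there is a $v$ with $\rho(v)=t$ and $\delta(v)\leq c^{-1}(|\Lambda-\Lambda_{FS}|\,t^2+t^4)$.
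\end{theorem}

The case $\Lambda=\Lambda_{FS}$ of \eqref{uniform} is \eqref{FP}, which we use as an input. The constants in both theorems are obtained by compactness and are not explicit.

One expects that $\Lambda_{FS}$ is the only exception in Theorem \ref{thm1}(iii), and that the optimizer is always unique up to symmetries. We do not prove these two statements. We do show that at any further exceptional value each optimizer is degenerate in at most one direction, and that the optimal constant is not twice differentiable there; see Proposition \ref{prop1} and Remark \ref{rem}.

Let us describe the closest earlier work on non-radial optimizers. Their axial symmetry is due to Smets and Willem \cite{SW} and Lin and Wang \cite{LinWang}. The branch that bifurcates at $\Lambda_{FS}$ was studied by expansions and numerically by Dolbeault and Esteban \cite{DE}. For $d=2$ the Euler--Lagrange equation is a nonlinear Schr\"odinger equation on a flat cylinder, and more is known. The local bifurcation is analyzed in \cite{ABIK}, and Berestycki and Wei \cite{BW} proved uniqueness and non-degeneracy for large $\Lambda$. For $(q,d)=(4,2)$, the recent preprint \cite{cubic} gives a complete classification, including uniqueness for every period. To our knowledge, Theorem \ref{thm1} is the first stability result that covers the whole symmetry breaking region.

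\subsection{A reformulation}\label{sec:reform}
The substitution $v(x)=|x|^{-\sqrt\Lambda}\,\phi(-\log|x|,x/|x|)$ identifies $\mathcal D^1_a(\R^d)$ isometrically with $H^1(\cC)$. Here $\cC:=\R\times\Sph^{d-1}$ has points $(s,\omega)$, and the norm is
\[
\|\phi\|^2:=\|\partial_s\phi\|_2^2+\|\nabla_\omega\phi\|_2^2+\Lambda\|\phi\|_2^2 .
\]
Inequality \eqref{CKN} becomes $\|\phi\|^2\geq C(\Lambda)\|\phi\|_q^2$ with $C(\Lambda)=C_{a,b}$. From now on $q$ and $d$ are fixed and $p:=q-1$.

Let $G=\R\times O(d)$ act on $\cC$ by translations in $s$ and orthogonal maps in $\omega$. We call $\phi$ and $\lambda\,\phi\circ g$ \emph{equivalent} if $\lambda\neq0$ and $g\in G$. Every non-zero optimizer is a multiple of a \emph{ground state}, that is, of a positive optimizer $u$ with
\begin{equation}\label{EL}
-\Delta u+\Lambda u=u^p\qquad\text{on }\cC.
\end{equation}
The linearized operator
\[
L:=-\Delta+\Lambda-pu^{p-1}
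\]
in $L^2(\cC)$ has essential spectrum $[\Lambda,\infty)$. Its form is non-negative on $\{r:\int u^pr=0\}$ by minimality, and $Lu=-(p-1)u^p$. Hence $L$ has exactly one negative eigenvalue, counted with multiplicity, and
\begin{equation}\label{orth}
\int_\cC u^pw=0\qquad\text{for all }w\in\Ker L .
\end{equation}
Let $T\subset\Ker L$ be spanned by the derivatives of $u$ along the action of $G$. We decompose orthogonally in $H^1(\cC)$,
\[
\Ker L=T\oplus K,\qquad H^1(\cC)=\R u\oplus T\oplus K\oplus N .
\]
As in \cite{FP}, the elements of $K$ are called \emph{non-trivial zero modes}.

Besides \eqref{FP}, we use the following known facts.
\begin{enumerate}
\item[(F1)] If $\|\phi_n\|_q=1$ and $\|\phi_n\|^2\to C(\Lambda)$, then, after translations, a subsequence converges in $H^1(\cC)$ to an optimizer. This is the concentration compactness principle; see \cite{Lions,CW}.
\item[(F2)] For $\Lambda=\Lambda_{FS}$ the ground state $u$ is unique up to translation. It is independent of $\omega$, it is even after a translation, and $K=\{u^{q/2}\,e\cdot\omega:e\in\R^d\}$; see \cite{DEL,FS} and \cite[Section 3.1]{FP}.
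\item[(F3)] Ground states and elements of $\Ker L$ are smooth and, with all their derivatives, are $O(e^{-\kappa|s|})$ for every $\kappa<\sqrt\Lambda$. Moreover, $u\geq c\,e^{-\sqrt\Lambda|s|}$ and $|\nabla^ju|\leq C_ju$ for all $j$. These are standard consequences of the comparison principle, Harnack's inequality, and Schauder estimates.
\end{enumerate}

To vary the parameter near a given value $\Lambda$, we use the quotients
\[
E_\tau(\phi):=\frac{\|\partial_s\phi\|_2^2+\tau\|\nabla_\omega\phi\|_2^2+\Lambda\|\phi\|_2^2}{\|\phi\|_q^2},
\qquad
m(\phi):=\partial_\tau E_\tau(\phi)=\frac{\|\nabla_\omega\phi\|_2^2}{\|\phi\|_q^2}.
\]
Both are constant on equivalence classes. The map $\phi\mapsto\phi(\sqrt\tau s,\omega)$ turns the two sides of the inequality with parameter $\Lambda/\tau$ into constant multiples of the numerator and denominator of $E_\tau$. Thus $\delta$ becomes $\delta_\tau:=1-(\inf E_\tau)/E_\tau$, and $\rho$ becomes the relative distance $\rho_\tau$ to the minimizers of $E_\tau$, in the norm given by the numerator. These norms are uniformly equivalent for $\tau$ near $1$.

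Since $E_\tau/E_1\to1$ uniformly as $\tau\to1$, (F1) implies the following.
\begin{enumerate}
\item[(F1$'$)] For every $\epsilon>0$ there is an $\eta>0$ such that, if $|\tau-1|\leq\eta$ and $\delta_\tau(\phi)\leq\eta$, then $\phi$ is equivalent to a function within distance $\epsilon$ of a ground state for $\Lambda$.
\end{enumerate}

\subsection{Strategy of the proof}
The method of Bianchi and Egnell gives quadratic stability if $K=\{0\}$ for every ground state. For $\Lambda>\Lambda_{FS}$ we cannot compute $K$. We prove instead that every non-trivial zero mode couples to the parameter at first order.

\begin{proposition}[Transversality of non-trivial zero modes]\label{prop1}
Let $\Lambda>\Lambda_{FS}$, let $u$ be a ground state, and let $w\in K\setminus\{0\}$. Then
\[
\int_\cC\nabla_\omega u\cdot\nabla_\omega w=-\Lambda\int_\cC uw\neq0 .
\]
In particular, $\dim K\leq1$.
\end{proposition}

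This is the main new ingredient. For radial functions on $\R^d$, a second eigenfunction changes sign once, so it cannot be orthogonal to both $u$ and $u^p$. This argument is used in \cite{CGNT,FL}. Our $u$ depends on two variables, and the nodal set of $w$ need not be a level set of $u$.

We therefore work on $\cC\times\cC$ and use the isometry that exchanges only the two $s$-variables. It shows first that $u$ is log-supermodular. It then yields a Perron--Frobenius theorem for antisymmetric functions, which replaces oscillation theory. The ideas behind this come from probability and statistical mechanics: duplication of variables \cite{Ginibre}, the lattice condition of \cite{FKG}, and the existence of monotone second eigenfunctions for order-preserving dynamics \cite{Nacu}.

The next proposition confines possible degeneracies to a bounded set of parameters. Its proof is a standard blow-up argument, and for $d=2$ the result is contained in \cite{BW}.

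\begin{proposition}[Absence of non-trivial zero modes for large $\Lambda$]\label{prop2}
There is a $\Lambda_*(q,d)<\infty$ such that $K=\{0\}$ for every ground state with $\Lambda\geq\Lambda_*$.
\end{proposition}

Finally, we reduce the problem to an analytic function on $K\times\R$. Engelstein, Neumayer, and Spolaor \cite{ENS} used such a reduction to prove stability on closed manifolds, and Dancer \cite{Dancer} used analyticity to study generic non-degeneracy on strips. Here some care is needed, because $u$ decays and $t\mapsto t^p$ need not be analytic at $0$.

\begin{proposition}[Analytic reduction to the non-trivial zero modes]\label{prop3}
Let $\Lambda\geq\Lambda_{FS}$ and let $u$ be a ground state. There are $\epsilon,c>0$ and a real analytic map $(\xi,\tau)\mapsto\zeta(\xi,\tau)\in N$, defined for $\xi\in K$ with $\|\xi\|<\epsilon$ and $|\tau-1|<\epsilon$, such that
\[
u_{\xi,\tau}:=u+\xi+\zeta(\xi,\tau)\qquad\text{and}\qquad f(\xi,\tau):=E_\tau(u_{\xi,\tau})
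\]
have the following properties.
\begin{enumerate}
\item[(a)] The function $f$ is real analytic, and
\[
\|\zeta(\xi,1)\|=O(\|\xi\|^2),\qquad f(\xi,1)=C(\Lambda)+O(\|\xi\|^4),\qquad \partial_\tau f(\xi,\tau)=m(u_{\xi,\tau}).
\]
\item[(b)] For $z\in N$ with $\|z\|<\epsilon$ one has $E_\tau(u+\xi+z)\geq f(\xi,\tau)+c\|z-\zeta(\xi,\tau)\|^2$.
\item[(c)] If $g\in G$ and $u\circ g=u$, then $u_{\xi\circ g,\tau}=u_{\xi,\tau}\circ g$.
\item[(d)] Every $\phi$ with $\|\phi-u\|\leq\|u\|/4$ is equivalent to some $u+\xi+z$ with $\xi\in K$, $z\in N$, and $\|\xi+z\|\leq2\|\phi-u\|$.
\end{enumerate}
\end{proposition}

We now deduce the two theorems from these propositions. We write $\lesssim$, $\gtrsim$, and $\asymp$ for bounds up to positive constants.

\begin{proof}[Proof of Theorem \ref{thm2}]
We apply Proposition \ref{prop3} at $\Lambda_{FS}$. It suffices to prove the assertions for $\delta_\tau$ and $\rho_\tau$, with $|\tau-1|$ in place of $|\Lambda-\Lambda_{FS}|$. All implicit constants are uniform for small $\xi$ and $\tau-1$.

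\emph{Step 1.} By (F2) and (c), $f(\xi,\tau)=h(\|\xi\|^2,\tau)$ with a function $h(y,\tau)$ that is analytic near $(0,1)$. Also by (c), $u_{0,\tau}$ is independent of $\omega$, so $\partial_\tau h(0,\tau)=0$. Therefore
\begin{equation}\label{beta}
m(u_{\xi,\tau})=\partial_\tau h(\|\xi\|^2,\tau)=\|\xi\|^2\beta(\|\xi\|^2,\tau)
\end{equation}
with $\beta$ analytic. By (a) and (F2), $\|\nabla_\omega u_{\xi,1}\|_2\asymp\|\xi\|$. This gives $\partial_y\partial_\tau h(0,1)=\beta(0,1)>0$. It also gives $\rho_1(u_{\xi,1})\gtrsim\|\xi\|$, since the minimizers of $E_1$ are independent of $\omega$. Now (a) yields $\partial_yh(0,1)=0$, and then \eqref{FP} yields $\partial_y^2h(0,1)>0$.

By the implicit function theorem, $\partial_yh$ is the product of a positive analytic function and $y-y_0(\tau)$, where $y_0(1)=0$ and $y_0'(1)<0$. Put
\[
r_\tau:=\sqrt{\max\{y_0(\tau),0\}},\qquad D:=\big|\|\xi\|-r_\tau\big| .
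\]
Integrating $\partial_yh$ from $r_\tau^2$ to $\|\xi\|^2$, we find
\begin{equation}\label{landau}
f(\xi,\tau)-h(r_\tau^2,\tau)\asymp|\tau-1|D^2+D^4 .
\end{equation}
For $\tau<1$ we used here that $(\|\xi\|^2-r_\tau^2)^2\asymp D^2(r_\tau^2+D^2)$ and $r_\tau^2\asymp1-\tau$.

\emph{Step 2.} By (F1$'$) and (d), every function with small $\delta_\tau$ is equivalent to some $\phi=u+\xi+z$ with small $\xi$ and $z$. By (b) and \eqref{landau},
\[
E_\tau(\phi)-h(r_\tau^2,\tau)\gtrsim|\tau-1|D^2+D^4+\|z-\zeta(\xi,\tau)\|^2 .
\]
Hence $\inf E_\tau=h(r_\tau^2,\tau)$, and the minimizers are, up to equivalence, the functions $u_{\xi,\tau}$ with $\|\xi\|=r_\tau$. By (c) these form a single class. Moreover,
\[
\rho_\tau(\phi)\lesssim D+\|z-\zeta(\xi,\tau)\| .
\]
This proves \eqref{uniform} when $\delta_\tau$ is below a fixed threshold. Above the threshold, \eqref{uniform} follows from $\rho_\tau\leq1$.

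\emph{Step 3.} The function $\sqrt m$ is Lipschitz near $u$ and constant on the minimizers of $E_\tau$. By \eqref{beta}, its value at $u_{\xi,\tau}$ differs from that constant by an amount $\gtrsim D$. Hence $\rho_\tau(u_{\xi,\tau})\asymp D$. As $\|\xi\|$ increases from $r_\tau$ to a fixed small number, $\rho_\tau(u_{\xi,\tau})$ takes every value in $(0,\eta]$, provided $\eta$ is small. The last assertion now follows from \eqref{landau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\Lambda\leq\Lambda_{FS}$, parts (i) and (ii) are the results of \cite{DEL,WW1,WW2,FP} recalled above, with $\gamma=2$ for $\Lambda<\Lambda_{FS}$ and $\gamma=4$ for $\Lambda=\Lambda_{FS}$.

Let $\Lambda>\Lambda_{FS}$. By Proposition \ref{prop1}, every ground state $u$ has $K=\{0\}$ or $K=\R w$ with $w\neq0$. In the second case we write $u_{t,\tau}$ and $f(t,\tau)$ for $u_{tw,\tau}$ and $f(tw,\tau)$. Then (a), \eqref{orth}, and Proposition \ref{prop1} give
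\begin{equation}\label{mixed}
\partial_t\partial_\tau f(0,1)=\frac{d}{dt}\Big|_{t=0}m(u_{t,1})=\frac{2}{\|u\|_q^2}\int_\cC\nabla_\omega u\cdot\nabla_\omega w\neq0 .
\end{equation}

\emph{Step 1.} We prove (i). By (F1), the ground states modulo $G$ form a compact metric space, on which $m$ is continuous. Suppose that this space is infinite. Then its non-isolated points form a non-empty compact set, and we choose $u$ maximizing $m$ on that set.

If $\xi=0$ were the only small solution of $f(\xi,1)=C(\Lambda)$, the class of $u$ would be isolated by (b) and (d). So $K=\R w$, and the analytic function $f(\cdot,1)$ is constant. Thus all $u_{t,1}$ are optimizers. By \eqref{mixed}, $m$ is strictly monotone along this curve near $t=0$. The corresponding classes are therefore distinct and non-isolated, and some of them have a larger value of $m$ than $u$. This is a contradiction.

\emph{Step 2.} We prove (ii). If $K=\{0\}$, set $\gamma_u:=2$. If $K=\R w$, then $f(\cdot,1)$ is not constant, by Step 1 and \eqref{mixed}. It has a minimum at $0$, so
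\[
f(t,1)-C(\Lambda)\asymp t^{\gamma_u}
\]
with an even integer $\gamma_u$, and $\gamma_u\geq4$ by (a). In both cases (a) and (b) show that
\[
E_1(u+\xi+z)-C(\Lambda)\gtrsim\|\xi+z\|^{\gamma_u}
\]
for small $\xi$ and $z$. Let $\gamma$ be the largest $\gamma_u$ among the finitely many classes. By (F1$'$) and (d), $\delta_1\gtrsim\rho_1^\gamma$ whenever $\delta_1$ is small, and hence always.

The power is never smaller than $2$. Indeed, $E_1$ is of class $C^2$ and has vanishing gradient at the optimizers, so $\delta_1\lesssim\rho_1^2$ near a ground state. If $K=\R w$, then $m$ is Lipschitz near $u$ and equals $m(u)$ on all nearby optimizers. Thus \eqref{mixed} gives
\begin{equation}\label{sharp}
\rho_1(u_{t,1})\asymp|t|,\qquad\text{while}\qquad\delta_1(u_{t,1})\asymp t^{\gamma_u}.
\end{equation}
So $\gamma$ is optimal.

\emph{Step 3.} We prove (iii). Suppose that $\gamma>2$ for a sequence of distinct values $\Lambda_n>\Lambda_{FS}$. Choose for each of them a ground state $u_n$ with $K\neq\{0\}$. By \eqref{sharp},
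\begin{equation}\label{fail}
\text{no bound $\delta\geq c\rho^2$ with $c>0$ holds in any neighborhood of $u_n$.}
\end{equation}
By Proposition \ref{prop2} and Theorem \ref{thm2}, we may assume that $\Lambda_n\to\Lambda\in(\Lambda_{FS},\infty)$ and $\Lambda_n\neq\Lambda$. After rescaling $s$, we regard $u_n$ as a minimizer of $E_{\tau_n}$, where $\tau_n:=\Lambda/\Lambda_n\neq1$.

By (F1$'$), Step 1, (d), and (b), we may pass to a subsequence and to equivalent functions so that $u_n=u_{\xi_n,\tau_n}$ with $\xi_n\to0$. Here Proposition \ref{prop3} is applied at a fixed ground state $u$ for $\Lambda$. We claim that, for large $n$ and all $\xi$ in a fixed neighborhood of $0$,
\begin{equation}\label{claim}
f(\xi,\tau_n)-f(\xi_n,\tau_n)\geq c_n\|\xi-\xi_n\|^2\qquad\text{with }c_n>0 .
\end{equation}
Together with (b) and (d), this gives $\delta_{\tau_n}\geq c_n'\rho_{\tau_n}^2$ in a fixed neighborhood of $u$, contradicting \eqref{fail}.

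If $K=\{0\}$, the claim is trivial. Otherwise write $\xi_n=t_nw$. By \eqref{mixed}, the zeros of $\partial_tf$ near $(0,1)$ form an analytic graph $\tau=\vartheta(t)$. The function $\vartheta-1$ vanishes at $0$ to the same order as $\partial_tf(\cdot,1)$, namely to the odd order $\gamma_u-1$. So, on a fixed compact interval around $0$, $\vartheta$ is injective and $\vartheta'(t)\neq0$ for $t\neq0$.

The minimum point $t_n$ is therefore the only critical point of $f(\cdot,\tau_n)$ in this interval. Since $\tau_n\neq1$, we have $t_n\neq0$, and so
\[
\partial_t^2f(t_n,\tau_n)=-\partial_t\partial_\tau f(t_n,\tau_n)\,\vartheta'(t_n)\neq0 .
\]
This proves \eqref{claim}.
\end{proof}

\begin{remark}\label{rem}
An exceptional value $\Lambda>\Lambda_{FS}$ would be visible in the optimal constant. Take a ground state with $K=\R w$. By Proposition \ref{prop1}, we may choose the sign of $w$ so that $\|u_{t,1}\|_2^2/\|u_{t,1}\|_q^2$ has positive derivative at $t=0$. Using $u_{\mp t,1}$ as a trial function at $\Lambda\pm h$, we get, for small $t,h>0$,
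\[
C(\Lambda+h)+C(\Lambda-h)-2C(\Lambda)\leq c_1t^4-c_2ht
\]
with $c_1,c_2>0$. The minimum over $t$ is $-c_3h^{4/3}$. Hence quadratic stability holds at every $\Lambda>\Lambda_{FS}$ at which this second difference is $o(h^{4/3})$.
\end{remark}

Sections \ref{sec2}, \ref{sec3}, and \ref{sec4} contain the proofs of Propositions \ref{prop1}, \ref{prop2}, and \ref{prop3}, in this order.

\section{Transversality of non-trivial zero modes}\label{sec2}

In this section $\Lambda>\Lambda_{FS}$ and $u$ is a ground state. After applying an element of $G$, we assume that $u$ attains its maximum at $o:=(0,e_d)$. We denote by $\theta\in[0,\pi]$ the angle between $\omega$ and $e_d$.

\subsection{Symmetry and monotonicity}
The assertions about $u$ in the next lemma are known; see \cite{CW,SW,LinWang}. We include the short proof by polarization, following \cite{BWW}.

\begin{lemma}[Shape of ground states and zero modes]\label{lem1}
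The function $u$ and all elements of $K$ depend only on $(|s|,\theta)$. Moreover, $\partial_su<0$ for $s>0$ and $\partial_\theta u<0$ for $0<\theta<\pi$. The form of $L$ is non-negative on $H^1_0(\{s>0\})$.
\end{lemma}

\begin{proof}
Let $R$ be the reflection of $\cC$ in a hypersurface $\{s=s_0\}$ or $\{e\cdot\omega=0\}$, and let $\mathcal H$ be one of the two open halves. Define $u^*$ as $\max\{u,u\circ R\}$ on $\mathcal H$ and as $\min\{u,u\circ R\}$ elsewhere. This operation preserves $\|\cdot\|$ and $\|\cdot\|_q$, so $u^*$ is a ground state.

On $\mathcal H$, the function $|u-u\circ R|=u^*-u^*\circ R$ is thus a non-negative supersolution for $-\Delta+\Lambda$. By the strong maximum principle, $u-u\circ R$ either vanishes identically or has no zero in $\mathcal H$. If $o\in\mathcal H$, it follows that $u\geq u\circ R$ in $\mathcal H$. Consequently $u(s,\omega)\geq u(s',\omega)$ if $|s|<|s'|$, and $u(s,\omega)\geq u(s,\omega')$ if $\theta<\theta'$. By continuity, $u$ is a non-increasing function of $|s|$ and $\theta$.

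Differentiating \eqref{EL} gives $L\partial_su=0$ and, for $0<\theta<\pi$,
\[
\big(L+(d-2)\sin^{-2}\theta\big)\partial_\theta u=0 .
\]
Neither derivative vanishes identically, since $u$ decays and is not radial. The strong maximum principle gives the strict inequalities.

Now let $R$ be the reflection in $\{s=0\}$, or in $\{e\cdot\omega=0\}$ with $e\perp e_d$. Then $T$ contains a function that is odd under $R$ and positive on one half $\mathcal H$, namely $-\partial_su$ or $-(e\cdot\omega)\,\partial_\theta u/\sin\theta$. Hence $0$ is the lowest Dirichlet eigenvalue of $L$ on $\mathcal H$, and it is simple. This proves the last assertion, and it shows that every $R$-odd element of $\Ker L$ lies in $T$. For $w\in K$ we obtain $w-w\circ R\in K\cap T=\{0\}$. Invariance under all these reflections means that $w$ depends only on $(|s|,\theta)$.
\end{proof}

\subsection{A four-point inequality}
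We denote points of $\cC\times\cC$ by $(x,x')$, with $x=(s,\omega)$ and $x'=(s',\omega')$. Let $S$ exchange $s$ with $s'$, and let $S'$ exchange $\omega$ with $\omega'$. These are commuting isometries, and $SS'$ exchanges $x$ with $x'$. The set
\[
\Omega:=\{(x,x'):\ |s|<s',\ \theta<\theta'\}
\]
is open. It is connected, as one sees by moving $\omega$ to $e_d$ and $\omega'$ to $-e_d$ along meridians. Its images under the group generated by $S$, $S'$, and $s'\mapsto-s'$ cover $\cC\times\cC$ up to a null set.

We abbreviate
\[
A:=u(s,\omega),\qquad A':=u(s',\omega'),\qquad B:=u(s',\omega),\qquad B':=u(s,\omega').
\]
By Lemma \ref{lem1},
\begin{equation}\label{order}
A'<B<A\qquad\text{and}\qquad A'<B'<A\qquad\text{in }\Omega .
\end{equation}

\begin{lemma}[Log-supermodularity]\label{lem2}
In $\Omega$ one has
\[
AA'\geq BB'\qquad\text{and}\qquad A^{p-1}+(A')^{p-1}>B^{p-1}+(B')^{p-1}.
\]
\end{lemma}

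\begin{proof}
The function $F:=BB'-AA'$ is smooth, belongs to $H^2(\cC\times\cC)$, and vanishes on $\partial\Omega$. Since $S$ is an isometry, \eqref{EL} gives
\[
(-\Delta+2\Lambda)F=B^pB'+B(B')^p-AA'\big(A^{p-1}+(A')^{p-1}\big),
\]
where $\Delta$ is the Laplacian of $\cC\times\cC$.

Consider a point of $\Omega$ where $F>0$, and put $\tilde B:=AA'/B'$. Then $\tilde B<B$ and $F=(B-\tilde B)B'$. The function $t\mapsto t^{p-1}+(AA'/t)^{p-1}$ is convex in $\log t$ and takes the same value at $A$ and $A'$. By \eqref{order}, evaluation at $t=B'$ gives
\[
\tilde B^{p-1}+(B')^{p-1}\leq A^{p-1}+(A')^{p-1}.
\]
Therefore, at such a point,
\begin{equation}\label{sub}
(-\Delta+2\Lambda)F\leq(B^p-\tilde B^p)B'+(B-\tilde B)(B')^p\leq\big(pB^{p-1}+(B')^{p-1}\big)F .
\end{equation}

Let $F_+$ be the positive part of $F$ in $\Omega$, extended by zero. It belongs to $H^1(\cC\times\cC)$. We use the coordinates $y=(s',\omega)$ and $y'=(s,\omega')$, in which $B=u(y)$ and $B'=u(y')$. Testing \eqref{sub} with $F_+$ yields
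\begin{multline*}
\iint\Big(|\nabla_yF_+|^2+\big(\Lambda-pu(y)^{p-1}\big)F_+^2\Big)\,dy\,dy'\\
+\iint\Big(|\nabla_{y'}F_+|^2+\big(\Lambda-u(y')^{p-1}\big)F_+^2\Big)\,dy\,dy'\leq0 .
\end{multline*}
The first integral is non-negative by Lemma \ref{lem1}, because $F_+$ vanishes for $s'\leq0$. The second is non-negative because $u>0$ lies in the kernel of $-\Delta+\Lambda-u^{p-1}$, so that $0$ is the simple lowest eigenvalue of this operator.

Thus the second integral vanishes, and $F_+(y,\cdot)$ is a multiple of $u$ for almost every $y$. Since $F_+(y,\cdot)$ vanishes for $|s|\geq s'$, the multiple is zero. This proves $AA'\geq BB'$.

Using this and \eqref{order}, we obtain
\begin{multline*}
A^{p-1}\big(A^{p-1}+(A')^{p-1}-B^{p-1}-(B')^{p-1}\big)\\
\geq\big(A^{p-1}-B^{p-1}\big)\big(A^{p-1}-(B')^{p-1}\big)>0 ,
\end{multline*}
which is the second assertion.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}
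Let $\lambda_0<0$ be the negative eigenvalue of $L$, and let $\psi>0$ be the corresponding $L^2$-normalized eigenfunction. Since $\lambda_0$ is simple, $\psi$ depends only on $(|s|,\theta)$.

\emph{Step 1.} Put $W(x,x'):=pu(x)^{p-1}+pu(x')^{p-1}$, and consider the form
\[
\mathcal Q(\Psi):=\iint\big(|\nabla\Psi|^2+(2\Lambda-\lambda_0-W)\Psi^2\big)
\]
of the operator $L\otimes1+1\otimes L-\lambda_0$. It is non-negative on \emph{antisymmetric} functions, meaning those with $\Psi(x,x')=-\Psi(x',x)$.

Indeed, let $P$ be the projection onto $\psi$, so that $L\geq\lambda_0P$. On antisymmetric functions $P\otimes P=0$, and hence
\[
P\otimes1+1\otimes P=1-(1-P)\otimes(1-P)\leq1 .
\]
As $\lambda_0<0$, the claim follows. The operator commutes with the exchange of $x$ and $x'$. So every antisymmetric $\Psi\in H^1$ with $\mathcal Q(\Psi)=0$ is a smooth solution of
\begin{equation}\label{two}
(-\Delta+2\Lambda-\lambda_0-W)\Psi=0 .
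\end{equation}

Given $w\in K\setminus\{0\}$, we set
\[
\Phi(x,x'):=w(x)\psi(x')-\psi(x)w(x').
\]
This function is non-zero and antisymmetric, and $\mathcal Q(\Phi)=0$.

\emph{Step 2.} We split
\[
\Phi=\Phi_1+\Phi_2,\qquad\Phi_1:=\tfrac12(\Phi-\Phi\circ S),\qquad\Phi_2:=\tfrac12(\Phi+\Phi\circ S),
\]
and claim that, after possibly replacing $w$ by $-w$,
\begin{equation}\label{pos}
\Phi_1>0\quad\text{and}\quad\Phi_2>0\qquad\text{in }\Omega .
\end{equation}

The function $\Phi_1$ is odd under $S$ and even under $S'$, and $\Phi_2$ has the opposite parities. By Lemma \ref{lem1}, both depend only on $(|s|,\theta,|s'|,\theta')$. Hence $\Phi_1$ vanishes where $|s|=|s'|$, and $\Phi_2$ vanishes where $\theta=\theta'$. Define
\[
\sigma_1:=\sgn(|s'|-|s|),\qquad\sigma_2:=\sgn(\theta'-\theta),\qquad\tilde\Phi_j:=\sigma_j|\Phi_j| .
\]
Since $\Phi_j$ vanishes where $\sigma_j$ jumps, $\tilde\Phi_j$ lies in $H^1$ and $|\nabla\tilde\Phi_j|=|\nabla\Phi_j|$ almost everywhere. Moreover, $\tilde\Phi_j$ has the same parities as $\Phi_j$. In particular, $\tilde\Phi:=\tilde\Phi_1+\tilde\Phi_2$ is antisymmetric.

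Write $W=W_e+W_o$ with $W_e$ even and $W_o$ odd under $S$. Since $W$ is invariant under $SS'$, the function $W_o$ is also odd under $S'$. By Lemma \ref{lem2}, $W_o>0$ in $\Omega$, and so $W_o=\sigma_1\sigma_2|W_o|$. By parity,
\[
\mathcal Q(\Phi)=\sum_{j=1}^2\iint\big(|\nabla\Phi_j|^2+(2\Lambda-\lambda_0-W_e)\Phi_j^2\big)-2\iint W_o\Phi_1\Phi_2 ,
\]
and the same formula holds for $\tilde\Phi$. Therefore
\[
0\leq\mathcal Q(\tilde\Phi)=\mathcal Q(\tilde\Phi)-\mathcal Q(\Phi)=-2\iint\big(|W_o\Phi_1\Phi_2|-W_o\Phi_1\Phi_2\big)\leq0 .
\]
It follows that $\Phi_1\Phi_2\geq0$ in $\Omega$ and that $\tilde\Phi$ solves \eqref{two}. The odd and even parts of that equation are
\[
(-\Delta+2\Lambda-\lambda_0-W_e)\tilde\Phi_1=W_o\tilde\Phi_2,\qquad(-\Delta+2\Lambda-\lambda_0-W_e)\tilde\Phi_2=W_o\tilde\Phi_1 .
\]
In $\Omega$, both functions and both right sides are non-negative. By the strong maximum principle, each $\tilde\Phi_j$ is either positive or identically zero there. If one vanishes identically, its equation forces the other to vanish as well, and then $\Phi=0$. So both are positive.

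Thus $\Phi_1$ and $\Phi_2$ have no zeros in the connected set $\Omega$, and their signs agree. This proves \eqref{pos}.

\emph{Step 3.} We pair $\Phi$ with the antisymmetric function
\[
\Theta(x,x'):=u(x)^pu(x')-u(x)u(x')^p .
\]
By Lemma \ref{lem2} and \eqref{order}, we have in $\Omega$
\[
\Theta=AA'\big(A^{p-1}-(A')^{p-1}\big)>BB'\,\big|B^{p-1}-(B')^{p-1}\big|=|\Theta\circ S| .
\]
Hence the parts $\Theta_1$ and $\Theta_2$, defined as in Step 2, are positive in $\Omega$. The products $\Phi_j\Theta_j$ are invariant under $S$, $S'$, and $s'\mapsto-s'$, so they are positive almost everywhere. The mixed products are odd under $S$ and integrate to zero. We conclude that
\[
0<\frac12\iint\Phi\,\Theta=\int_\cC u^pw\int_\cC u\psi-\int_\cC uw\int_\cC u^p\psi .
\]
The first term on the right vanishes by \eqref{orth}. Thus $\int uw\neq0$. In particular, the linear functional $w\mapsto\int uw$ is injective on $K$, so $\dim K\leq1$.

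Finally, $s\,\partial_su\in H^2(\cC)$ by (F3), and $L(s\,\partial_su)=-2\partial_s^2u$. Hence $\int\partial_su\,\partial_sw=0$. Testing \eqref{EL} with $w$ and using \eqref{orth}, we obtain $\int\nabla_\omega u\cdot\nabla_\omega w=-\Lambda\int uw$. \qed

\section{Absence of non-trivial zero modes for large \texorpdfstring{$\Lambda$}{Lambda}}\label{sec3}

\subsection{Proof of Proposition \ref{prop2}}
We use the following classical result \cite{GNN,Kwong,Weinstein}; see also \cite{CGNT}. If $Q\in H^1(\R^d)$ is a positive solution of $-\Delta Q+Q=Q^p$ with $2<p+1<2^*$, then $Q$ decays exponentially, and the kernel of $-\Delta+1-pQ^{p-1}$ in $L^2(\R^d)$ is spanned by $\partial_1Q,\dots,\partial_dQ$.

Suppose that $\Lambda_n\to\infty$ and that $u_n$ are ground states, positioned as in Section \ref{sec2}, with non-trivial zero modes $w_n\neq0$. We multiply the metric of $\cC$ by $\Lambda_n$ and set $U_n:=\Lambda_n^{-1/(p-1)}u_n$. In the new metric,
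\[
-\Delta U_n+U_n=U_n^p,\qquad-\Delta w_n+w_n=pU_n^{p-1}w_n .
\]
In normal coordinates $y$ at $o$, the new metrics converge smoothly on compact sets to the Euclidean one. By Lemma \ref{lem1}, $U_n$ and $w_n$ are even in $y$.

The function $U_n$ minimizes $\|\cdot\|_{H^1}^2/\|\cdot\|_q^2$ in the new metric, and $\|U_n\|_{H^1}^2$ is the minimal value raised to the power $q/(q-2)$. A fixed bump function in the coordinates $y$ shows that these values are bounded. Also $U_n(o)\geq1$, since $o$ is a maximum point. As $q<2^*$, local elliptic estimates show that a subsequence of $U_n$ converges in $C^2_{\rm loc}$ to an even, positive solution $Q\in H^1(\R^d)$.

Since $Q$ decays and $U_n$ decreases in $|s|$ and in $\theta$, there is a fixed radius $R$ such that $pU_n^{p-1}<1$ outside the ball $B_R(o)$ for all large $n$. Normalize $w_n$ so that $\max w_n=\|w_n\|_\infty=1$. At a maximum point of $w_n$, the equation gives $pU_n^{p-1}\geq1$. So this point lies in $B_R(o)$.

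A subsequence of $w_n$ therefore converges in $C^2_{\rm loc}$ to an even, bounded solution $w\neq0$ of $-\Delta w+w=pQ^{p-1}w$. The right side is in $L^2(\R^d)$, so $w\in H^2(\R^d)$. Hence $w$ is a linear combination of the odd functions $\partial_jQ$. This is a contradiction. \qed

\section{Analytic reduction to the non-trivial zero modes}\label{sec4}

By (F2) and Lemma \ref{lem1}, we may translate $u$ so that $u$ and all elements of $K$ are even in $s$.

\subsection{Spaces adapted to the decay}
Put
\[
\kappa:=\sqrt\Lambda,\qquad\chi(s):=\frac1{\cosh(\kappa s)},\qquad\mathcal A_\tau:=-\partial_s^2-\tau\Delta_\omega+\kappa^2 .
\]
Fix an integer $k>d/2$ and a number $\alpha$ with $1<\alpha<\min\{p,3\}$ and $\alpha^2\kappa^2<\kappa^2+d-1$. Let $H^k_e$ consist of the functions in $H^k(\cC)$ that are even in $s$. We use the Banach spaces
\[
X:=\R\chi\oplus\chi^\alpha H^{k+2}_e,\qquad Y:=\chi^\alpha H^k_e ,
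\]
with their natural norms. The space $X$ embeds continuously into $H^1(\cC)$. The operator $\Delta_\omega:X\to Y$ is bounded, because it annihilates $\chi$.

\begin{lemma}[Analyticity of the nonlinearity]\label{lem3}
The operator $\mathcal A_1:X\to Y$ is an isomorphism. The space $X$ contains $u$ and all even elements of $\Ker L$. The map $\phi\mapsto\phi^p$ is real analytic from a neighborhood of $u$ in $X$ to $Y$, and its derivative at $u$ is compact.
\end{lemma}

\begin{proof}
Since $\mathcal A_1\chi=2\kappa^2\chi^3\in Y$, the operator is bounded. It is injective, being positive in $L^2(\cC)$. To prove surjectivity, we treat functions with zero spherical means and functions of $s$ alone separately.

In the first case we expand in spherical harmonics of degree $\ell\geq1$ and take the Fourier transform in $s$. The symbol $\nu^2+\ell(\ell+d-2)+\kappa^2$ has real part $\gtrsim1+|\nu|^2+\ell^2$ in the strip $|\operatorname{Im}\nu|\leq\alpha\kappa$. By the Paley--Wiener theorem, $\mathcal A_1^{-1}$ maps such functions from $Y$ to $\chi^\alpha H_e^{k+2}$.

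In the second case, let $g\in Y$ depend only on $s$. After subtracting a multiple of $\mathcal A_1\chi$, we may assume that $\int_0^\infty g(t)\cosh(\kappa t)\,dt=0$. Then
\[
\phi(s):=\frac1\kappa\int_s^\infty\sinh\big(\kappa(s-t)\big)\,g(t)\,dt
\]
solves $\mathcal A_1\phi=g$ with $\phi'(0)=0$, so it is even. Since $\alpha>1$, Young's inequality on $(0,\infty)$ and the equation give $\phi\in\chi^\alpha H^{k+2}_e$.

By (F3) and $\alpha<p$, the functions $u^p$ and $u^{p-1}w$, for even $w\in\Ker L$, belong to $Y$. Applying $\mathcal A_1^{-1}$ shows that $u,w\in X$.

Let $\mathcal B$ be the Banach algebra of bounded pointwise multipliers of $H^k_e$. It contains $H^k_e$ and all even functions with bounded derivatives up to order $k$. By (F3) it contains $\chi/u$. Thus $\phi\mapsto\phi/u$ is bounded from $X$ to $\mathcal B$. For $\phi$ near $u$ in $X$ we therefore have $\phi>0$, and the series
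\[
\phi^p=u^p\sum_{j=0}^\infty\binom pj\Big(\frac{\phi-u}{u}\Big)^j
\]
converges absolutely in $Y$. This proves analyticity. The derivative at $u$ is multiplication by $pu^{p-1}$. It is compact from $X$ to $Y$ by Rellich's theorem, since $u^{p-1}$ decays together with its derivatives.
\end{proof}

\subsection{Proof of Proposition \ref{prop3}}

\emph{Step 1.} Since $q>2$, the map $(\phi,\tau)\mapsto E_\tau(\phi)$ is of class $C^2$ on $(H^1(\cC)\setminus\{0\})\times\R$. For $r$ orthogonal to $u$,
\begin{equation}\label{hess}
E_1(u+r)=C(\Lambda)+\|u\|_q^{-2}\Big(\|r\|^2-p\int_\cC u^{p-1}r^2\Big)+o(\|r\|^2).
\end{equation}
The quadratic form in parentheses is a compact perturbation of $\|r\|^2$. On the orthogonal complement of $u$ it is non-negative with null space $\Ker L$, so it is coercive on $N$. By continuity, $z\mapsto E_\tau(u+\xi+z)$ is uniformly convex on a small ball in $N$, for all small $\xi$ and $\tau-1$.

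The implicit function theorem gives a unique critical point $\zeta(\xi,\tau)$ in this ball, of class $C^1$ in $(\xi,\tau)$. We have $\zeta(0,1)=0$, and $\partial_\xi\zeta(0,1)=0$ because $K\subset\Ker L$. Uniform convexity gives (b), and uniqueness gives (c). Since $\zeta$ is a critical point, $\partial_\tau f=m(u_{\xi,\tau})$.

\emph{Step 2.} Let $\Pi$ be the orthogonal projection of $H^1(\cC)$ onto $N$. It commutes with $s\mapsto-s$, and $1-\Pi$ has the finite-dimensional range $\R u\oplus\Ker L$. By Lemma \ref{lem3}, $\Pi$ is therefore bounded on $X$.

For $\phi=u+\xi+z$ with small $\xi\in K$ and small $z\in X\cap N$, the condition that $z$ be a critical point reads
\[
\mathcal G(\xi,z,\tau):=\Pi\,\mathcal A_1^{-1}\Big(\mathcal A_\tau\phi-E_\tau(\phi)\,\|\phi\|_q^{2-q}\,\phi^p\Big)=0 .
\]
By Lemma \ref{lem3} and the identity $\|\phi\|_q^q=\int\phi\,\phi^p$, the quotient $E_\tau(\phi)$ and the map $\mathcal G$, with values in $X\cap N$, are analytic near $(0,0,1)$. Since $\Pi\mathcal A_1^{-1}u^p=\Pi u=0$, we have
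\[
\partial_z\mathcal G(0,0,1)=1-p\,\Pi\mathcal A_1^{-1}u^{p-1}\qquad\text{on }X\cap N .
\]
This is a compact perturbation of the identity. It is injective by the coercivity in Step 1, and hence invertible.

The analytic implicit function theorem provides an analytic solution $z(\xi,\tau)\in X\cap N$. By the uniqueness in Step 1, it equals $\zeta(\xi,\tau)$ near $(0,1)$. Thus $\zeta$ and $f$ are analytic, and $\|\zeta(\xi,1)\|=O(\|\xi\|^2)$.

By \eqref{hess}, the Taylor series of $f(\cdot,1)-C(\Lambda)$ has no terms of order at most two. Since this function is non-negative, it has no cubic terms either. This completes the proof of (a).

\emph{Step 3.} Let $\|\phi-u\|\leq\|u\|/4$. The inner product of $\phi$ and $u\circ g$ tends to zero as $g\to\infty$ in $G$. Hence $\|\phi-\lambda\,u\circ g\|$ attains its minimum over $(\lambda,g)\in\R\times G$. The minimum is at most $\|\phi-u\|$, which forces $|\lambda|\geq1/2$. At a minimum point, the function
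\[
r:=\lambda^{-1}\phi\circ g^{-1}-u
\]
is orthogonal to $\R u\oplus T$ and satisfies $\|r\|\leq2\|\phi-u\|$. This proves (d). \qed

\begin{thebibliography}{99}

\bibitem{ABIK} T. Akahori, Y. Bahri, S. Ibrahim, and H. Kikuchi, \emph{Pitchfork bifurcation at line solitons for nonlinear Schr\"odinger equations on the product space $\R\times\mathbb T$}, arXiv:2103.05887.

\bibitem{BWW} T. Bartsch, T. Weth, and M. Willem, \emph{Partial symmetry of least energy nodal solutions to some variational problems}, J. Anal. Math. \textbf{96} (2005), 1--18.

\bibitem{BW} H. Berestycki and J. Wei, \emph{On least energy solutions to a semilinear elliptic equation in a strip}, arXiv:1010.2289.

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991), 18--24.

\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg, \emph{First order interpolation inequalities with weights}, Compositio Math. \textbf{53} (1984), 259--275.

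\bibitem{CW} F. Catrina and Z.-Q. Wang, \emph{On the Caffarelli--Kohn--Nirenberg inequalities: sharp constants, existence (and nonexistence), and symmetry of extremal functions}, Comm. Pure Appl. Math. \textbf{54} (2001), 229--258.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007/08), 1070--1111.

\bibitem{cubic} \emph{Classification of positive solutions of the planar cubic Schr\"odinger equation decaying in one direction}, preprint (2026), arXiv:2612.16302.

\bibitem{Dancer} E. N. Dancer, \emph{Uniqueness and generic non-degeneracy on strips}, Adv. Nonlinear Stud. \textbf{2} (2002), 133--145.

\bibitem{DE} J. Dolbeault and M. J. Esteban, \emph{Branches of non-symmetric critical points and symmetry breaking in nonlinear elliptic partial differential equations}, Nonlinearity \textbf{27} (2014), 435--465.

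\bibitem{DEL} J. Dolbeault, M. J. Esteban, and M. Loss, \emph{Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces}, Invent. Math. \textbf{206} (2016), 397--440.

\bibitem{DET} J. Dolbeault, M. J. Esteban, and G. Tarantello, \emph{The role of Onofri type inequalities in the symmetry properties of extremals for Caffarelli--Kohn--Nirenberg inequalities, in two space dimensions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{7} (2008), 313--341.

\bibitem{ENS} M. Engelstein, R. Neumayer, and L. Spolaor, \emph{Quantitative stability for minimizing Yamabe metrics}, Trans. Amer. Math. Soc. Ser. B \textbf{9} (2022), 395--414.

\bibitem{FS} V. Felli and M. Schneider, \emph{Perturbation results of critical elliptic equations of Caffarelli--Kohn--Nirenberg type}, J. Differential Equations \textbf{191} (2003), 121--142.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn, and J. Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. \textbf{22} (1971), 89--103.

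\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. \textbf{210} (2013), 261--318.

\bibitem{FP} R. L. Frank and J. W. Peteranderl, \emph{Degenerate stability of the Caffarelli--Kohn--Nirenberg inequality along the Felli--Schneider curve}, Calc. Var. Partial Differential Equations \textbf{63} (2024), Paper No. 44.

\bibitem{GNN} B. Gidas, W.-M. Ni, and L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Mathematical Analysis and Applications, Part A, Academic Press, 1981, 369--402.

\bibitem{Ginibre} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. \textbf{16} (1970), 310--328.

\bibitem{Kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

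\bibitem{LW} H. Li and J. Wei, \emph{Sharp dimensional dependence of the stability constants in the Caffarelli--Kohn--Nirenberg inequality}, preprint (2026), arXiv:2610.41474.

\bibitem{LinWang} C.-S. Lin and Z.-Q. Wang, \emph{Symmetry of extremal functions for the Caffarelli--Kohn--Nirenberg inequalities}, Proc. Amer. Math. Soc. \textbf{132} (2004), 1685--1691.

\bibitem{Lions} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, parts 1 and 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 109--145 and 223--283.

\bibitem{Nacu} \c S. Nacu, \emph{Glauber dynamics on the cycle is monotone}, Probab. Theory Related Fields \textbf{127} (2003), 177--185.

\bibitem{SW} D. Smets and M. Willem, \emph{Partial symmetry and asymptotic behavior for some elliptic variational problems}, Calc. Var. Partial Differential Equations \textbf{18} (2003), 57--75.

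\bibitem{WW1} J. Wei and Y. Wu, \emph{On the stability of the Caffarelli--Kohn--Nirenberg inequality}, Math. Ann. \textbf{384} (2022), 1509--1546.

\bibitem{WW2} J. Wei and Y. Wu, \emph{Stability of the Caffarelli--Kohn--Nirenberg inequality: the existence of minimizers}, arXiv:2308.04667.

\bibitem{WW3} J. Wei and Y. Wu, \emph{Stability of the Caffarelli--Kohn--Nirenberg inequality along Felli--Schneider curve: critical points at infinity}, arXiv:2407.19366.

\bibitem{Weinstein} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.

\bibitem{ZZ} Y. Zhou and W. Zou, \emph{Degenerate stability of critical points of the Caffarelli--Kohn--Nirenberg inequality along the Felli--Schneider curve}, arXiv:2407.10849.

\end{thebibliography}

\end{document}
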